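\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\rmd}{\,{\rm d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}

\title{On the existence of triaxial galaxies:\\ Vlasov--Poisson equilibria without continuous Euclidean symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct compactly supported steady states of the three-dimensional gravitational Vlasov--Poisson system whose mass density has three distinct principal moments of inertia. They are stationary in an inertial frame, and neither the density nor the exterior field has a continuous symmetry. As in the fluid equilibria of Lortz \cite{L70} and Drivas--Elgindi--Ginsberg \cite{DEG}, closed orbits and reflections take the place of the missing symmetry. The solutions perturb Kurth's homogeneous ball and come in infinite dimensional families, parametrized by the periods of the stellar oscillations. Like Kurth's, their distribution functions are nonnegative and lie in $L^p$ for all $p<2$.
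\end{abstract}

\section{Introduction}

A galaxy in equilibrium is modeled by a distribution of stars $f(x,v)\geq0$ on $\R^3\times\R^3$ which is preserved by the motion in its own gravitational field. In units where $4\pi G=1$, this means
\begin{align}
v\cdot\nabla_xf-\nabla\Phi\cdot\nabla_vf&=0,\label{vlasov}\\
\Delta\Phi&=\rho[f]:=\int_{\R^3}f\rmd v,\label{poisson}
\end{align}
with $\Phi\to0$ at infinity. We call $f$ a \emph{steady state} if it is integrable, $\nabla\Phi$ is Lipschitz, and these equations hold in the sense of distributions. The first equation says that $f$ is a first integral of $\ddot x=-\nabla\Phi(x)$.

The only first integral available in every potential is the energy, and steady states which depend on the energy alone are spherically symmetric, see \cite{R07,AES17}. To go further one needs more integrals, and the existence theory obtains them from rotational symmetry. Spherical solutions are plentiful \cite{BFH86}. Axisymmetric ones were constructed by Rein \cite{R00}, see also \cite{SW17} and, in general relativity, \cite{AKR11}. One can put a non-symmetric $f$ on top of a spherical density by using the angular momentum vector, but this does not change the shape of the galaxy.

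Elliptical galaxies, on the other hand, are widely modeled as \emph{triaxial} \cite{BT08}. The evidence that such equilibria exist goes back to Schwarzschild \cite{S79}, who fixed a triaxial potential and searched numerically for nonnegative weights on its orbits which reproduce its density. The same was later done for the separable potentials of de Zeeuw \cite{dZ85}, see \cite{St87}. The exact non-axisymmetric solutions that we know of are of a different nature. Freeman's bars \cite{F66} are infinite cylinders, flat discs or rotating ellipsoids, and the binary galaxies of Jang--Seok \cite{JS22} are steady only in a rotating frame. It is noted in \cite{ABS08} that all known stationary Vlasov solutions are axisymmetric. To our knowledge it has remained open whether \eqref{vlasov}--\eqref{poisson} has any steady state whose density is not.

There is a similar difficulty for the steady Euler equations, where it led to Grad's conjecture. Lortz \cite{L70} saw that the steady transport equations can be solved without continuous symmetry if all the orbits are made to close. Drivas, Elgindi and Ginsberg \cite{DEG} used this to perturb a large symmetric flow, within a class with discrete symmetries, taking the dependence on the period of the orbits as the prescribed datum. Closed orbits also appear in the recent counterexamples to Grad's conjecture \cite{GLT26,La26}, and in the first family of \cite{La26} they are those of a resonant harmonic oscillator. Here we carry this idea over to phase space.

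\begin{thm}\label{mainthm}
There is $a\in(0,1)$ with the following property. Let $B_1,B_2,B_3$ be smooth even functions on $\R$ supported in $[-a,a]$. For all sufficiently small $|\ve|$ there is a steady state $f\geq0$ of \eqref{vlasov}--\eqref{poisson} such that:
\begin{enumerate}
\item[(i)] $f$ is compactly supported, even in $v$, and belongs to $L^p(\R^6)$ for $1\le p<2$.
\item[(ii)] The density $\rho$ is positive and $C^\infty$ on a compact convex body $\Omega_\ve$ with $C^\infty$ boundary, and vanishes outside. As $\ve\to0$, $\Omega_\ve$ tends to the unit ball and $\rho|_{\Omega_\ve}$ tends to $3$, in $C^\infty$.
\item[(iii)] In $\Omega_\ve$ we have $\Phi=V_1(x_1)+V_2(x_2)+V_3(x_3)+{\rm const}$, where $V_i$ is even, $V_i(0)=0$, and the oscillation in $V_i$ with energy $A^2/2$ has period $2\pi(1+\ve B_i(A))$.
\item[(iv)] If $\ve\neq0$ and the three numbers $I_i=\int_0^aB_i(A)A^3\sqrt{1-A^2}\rmd A$ are distinct, then so are the principal moments of inertia of $\rho$. The only Euclidean isometries preserving $\rho$, or the potential outside $\Omega_\ve$, are then the eight sign changes of the coordinates.
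\end{enumerate}
\end{thm}

Separability of the potential is not sufficient for such a result. A homogeneous ellipsoid with semi-axes $a_i$ has a quadratic interior potential. If its frequencies are rationally independent, each orbit fills a box. For an orbit that stays in the ellipsoid, the time average of $\sum x_i^2/a_i^2$ is then at most $1/2$, whereas the volume average is $3/5$. So no steady state has this density. What is missing are orbits which run along the boundary instead of meeting it at a corner.

We obtain such orbits by prescribing the period functions. The three periods in (iii) all equal $2\pi$ as soon as the amplitudes exceed $a$, so that \emph{an open set of orbits in phase space is closed}. At the same time, the Abel transform which recovers a potential from its period is nonlocal, so $V_i$ is anharmonic at all amplitudes and the galaxy is not round. We then superpose orbits in the manner of Schwarzschild. Closed orbits supply the density at the boundary, and box orbits supply an interior correction. The main work is to keep all the weights nonnegative. Compared with \cite{L70,DEG}, the orbits close because their periods agree, the reflections serve to remove solvability conditions, and no high order of symmetry is needed.

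We end with the limitations of the result. The function $f$ is unbounded, with the inverse square root singularity of the homogeneous ball. This is forced by the jump of $\rho$, since stars at depth $d$ which stay in $\Omega_\ve$ have normal velocity $O(\sqrt d)$. We do not know whether there are triaxial steady states with bounded or smooth $f$. Our examples are close to spherical, and we make no claim about their stability.

\section{Steady Vlasov and Angle Variables}

The base state occupies the closed unit ball $\B$, has density $3$, and has potential $|x|^2/2$ there, up to a constant. With $Z=x+iv\in\mathbb{C}^3$, the flow is $Z\mapsto e^{-it}Z$, and every orbit is an ellipse
\begin{equation}\label{ellipse}
x(t)=p\cos t+v'\sin t,\qquad v'\perp p,\quad |v'|\le|p|.
\end{equation}
The minimum and maximum of $d_*=1-|x|^2$ along the orbit are
\[
s=1-|p|^2,\qquad S=1-|v'|^2 .
\]
The orbit stays in $\B$ if $s\geq0$, and it touches the boundary if $s=0$. The functions $s,S$ are smooth on the set $\{s<S\}$ of non-circular orbits, while
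\[
\sigma:=s+S=2-|x|^2-|v|^2,\qquad q:=sS=1-|x|^2-|v|^2+|x\times v|^2
\]
are polynomials. Computing the flux through $\{x\cdot v=0\}$ gives
\begin{equation}\label{liouville}
\rmd x\rmd v=(S-s)\,|p|^{-1}\rmd p\rmd v'\rmd t,\qquad |t|<\pi/2 .
\end{equation}
In terms of the radial and tangential velocities, $q=d_*(1-|v_{\rm tan}|^2)-v_{\rm rad}^2$. Rescaling $v_{\rm rad}$ by $\sqrt{d_*}$, we find
\begin{equation}\label{kurth}
\rho\big[q^{j-1/2}\one_{s>0}\big]=d_*^{\,j}\int_{\B}(1-|w|^2)^{j-1/2}\rmd w\qquad\text{in }\B.
\end{equation}
For $j=0$ the integral is $\pi^2$. Thus $3\pi^{-2}q^{-1/2}\one_{s>0}$ is a steady state, usually named after Kurth \cite{K78}.

We now define the perturbed potential. In this section $a\in(0,1)$ is arbitrary. Put
\begin{equation}\label{bdef}
b_i(y)=y\int_0^{\pi/2}B_i(y\sin\theta)\sin\theta\rmd\theta,\qquad \xi_i(y)=y+\ve b_i(y).
\end{equation}
For small $\ve$, each $\xi_i$ is an odd diffeomorphism of $\R$. We use coordinates $y_i=\xi_i^{-1}(x_i)$ and set
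\[
V_i(x_i)=\tfrac12y_i^2,\qquad W_\ve(x)=V_1(x_1)+V_2(x_2)+V_3(x_3).
\]
Formula \eqref{bdef} is the classical Abel inversion of the period function \cite[\S12]{LL}. Indeed,
\begin{equation}\label{abel}
\frac1{2\pi}\int_0^{2\pi}b_i'(A\cos\theta)\rmd\theta=B_i(A).
\end{equation}
For even monomials $B_i$ this follows from Wallis' integrals, and the general case follows by approximation in $C^1$ on bounded intervals.

\begin{defn}
A function on $\R^3$ is \emph{even} if it is even in each $x_i$, and a function on phase space is even if it is invariant under each reflection $(x_i,v_i)\mapsto(-x_i,-v_i)$. An even function of $Z$ is \emph{orbital} if it is invariant under $Z\mapsto e^{-it}Z$. It is \emph{admissible} if in addition, for each $i$, it is invariant under rotations of $Z_i$ alone on the set $\{|Z_i|\le a\}$.
\end{defn}

Limits as $\ve\to0$ are always taken in $C^\infty$ on compact sets.

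\begin{lemma}\label{closed}
There are smooth maps $\Psi_\ve:(x,v)\mapsto Z$, commuting with the reflections and tending to the identity, such that $|Z_i|^2=y_i^2+v_i^2$ and the flow of $W_\ve$ becomes
\begin{equation}\label{flow}
\dot Z_i=-\frac{i\,Z_i}{1+\ve B_i(|Z_i|)} .
\end{equation}
In particular, if all $|Z_i|\geq a$, the orbit is closed and $x(t+\pi)=-x(t)$. If $F$ is admissible, then $F\circ\Psi_\ve$ is a first integral.
\end{lemma}

\begin{proof}
We treat one coordinate and drop its index. The variable $z=y+iv$ satisfies $\dot z=-iz/\xi'(y)$. By \eqref{abel}, the function
\[
h(z)=1-\frac{\xi'({\rm Re}\,z)}{1+\ve B(|z|)}
\]
has mean zero on each circle about the origin. Hence $\varphi(z)=\frac1{2\pi}\int_0^{2\pi}\theta\,h(e^{-i\theta}z)\rmd\theta$ satisfies $\dot\varphi=h/\xi'$ along the flow. It is smooth, invariant under $z\mapsto-z$, and tends to zero with $\ve$. The variable $Z=e^{i\varphi}z$ then solves \eqref{flow}. Finally, the flow \eqref{flow} is the composition of $Z\mapsto e^{-it}Z$ with rotations of those $Z_i$ for which $|Z_i|\le a$.
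\end{proof}

Next we find a body whose own interior potential is $W_\ve$. Its density must be $\Delta W_\ve$, so only its shape is unknown. The argument is of the type introduced by Lichtenstein \cite{Li33}. We write $\Delta^{-1}$ for convolution with $-1/(4\pi|x|)$. For a function $h$ on $\Sp$ put
\[
X_h(x)=\big(1+\chi_0(|x|)\,h(x/|x|)\big)x,
\]
where $\chi_0\in C_c^\infty(\frac12,\frac32)$ equals $1$ near $1$.

\begin{lemma}\label{domain}
For small $\ve$ there is an even $h_\ve\in C^\infty(\Sp)$, with $h_\ve\to0$, such that on $\Omega_\ve=X_{h_\ve}(\B)$
\begin{equation}\label{selfpot}
\Delta^{-1}\big(\one_{\Omega_\ve}\Delta W_\ve\big)=W_\ve+{\rm const}.
\end{equation}
Moreover,
\begin{equation}\label{quad}
\int_{\Omega_\ve}(x_i^2-x_j^2)\,\Delta W_\ve\rmd x=20\pi\ve\,(I_i-I_j)+O(\ve^2).
\end{equation}
\end{lemma}

\begin{proof}
Fix $k\geq2$ and let $h$ be small in $C^{k,1/2}(\Sp)$. Write $\Omega=X_h(\B)$, $\rho=\Delta W_\ve$, $\Phi=\Delta^{-1}(\rho\one_\Omega)$ and
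\[
H=x\cdot\nabla(\Phi-W_\ve).
\]
The function $H$ is harmonic in $\Omega$ and vanishes at the origin. So if $H$ is constant on $\pa\Omega$, then $H\equiv0$ in $\Omega$ and \eqref{selfpot} holds.

We first check that $H\circ X_h\in C^{k,1/2}(\B)$ depends smoothly on $(h,\ve)$. We have
\[
\Delta(x\cdot\nabla\Phi)=(2\rho+x\cdot\nabla\rho)\one_\Omega-\rho\,(x\cdot n)\,\delta_{\pa\Omega}.
\]
With $J=\det\nabla X_h$ and $\mathbb{A}=J(\nabla X_h)^{-1}(\nabla X_h)^{-T}$, the function $U=(x\cdot\nabla\Phi)\circ X_h$ is therefore the decaying solution of
\begin{equation}\label{pulled}
\Delta U={\rm div}\big((I-\mathbb{A})\nabla U\big)+J\,\big((2\rho+x\cdot\nabla\rho)\circ X_h\big)\one_\B-(\rho\circ X_h)(1+h)^3\delta_{\Sp}.
\end{equation}
We use the classical Schauder estimates for potentials \cite{DLM21}. For compactly supported data of class $C^{k-1,1/2}$ up to a smooth closed surface from both sides, the volume potential is $C^{k+1,1/2}$ from both sides. The single layer potential of a $C^{k-1,1/2}$ density is $C^{k,1/2}$ from both sides. Since $I-\mathbb{A}$ is compactly supported and small in $C^{k-1,1/2}$, equation \eqref{pulled} is solved by a Neumann series, which gives the smooth dependence.

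At $(h,\ve)=(0,0)$ we have $H\equiv0$ in $\B$. The derivative of $H\circ X_h$ in the direction $\dot h$ is therefore $x\cdot\nabla\Delta^{-1}(3\dot h\,\delta_{\Sp})$. Its interior trace multiplies spherical harmonics of degree $l$ by
\[
-\frac{3l}{2l+1}=-\frac32+\frac32\cdot\frac1{2l+1}.
\]
This operator is $-\frac32$ plus a multiple of the single layer operator, which is compact. It is injective on functions of mean zero, hence an isomorphism of that subspace of $C^{k,1/2}(\Sp)$. The implicit function theorem gives $h_\ve$ of mean zero, smooth in $\ve$, for which $H$ is constant on $\pa\Omega$. By uniqueness $h_\ve$ is even and, for small $\ve$, independent of $k$. So it tends to zero in every $C^k$.

For fixed $\ve$, smoothness follows from the theorem of Kinderlehrer--Nirenberg \cite{KN77}: if $u$ is $C^2$ up to a $C^1$ hypersurface from one side, $u=|\nabla u|=0$ on it, and $\Delta u$ is the restriction of a smooth nonvanishing function, then the hypersurface is $C^\infty$. We apply it to $u=W_\ve-\Phi+{\rm const}$ outside $\Omega_\ve$.

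Let $\mu$ be the derivative of the measure $\one_{\Omega_\ve}\Delta W_\ve$ at $\ve=0$. It is supported in $\B$, and by \eqref{selfpot} its potential there is $-\sum_ix_ib_i(x_i)$ plus a constant. Let $Y=x_i^2-x_j^2$, and let $P_2$ be the Legendre polynomial. Since $Y$ is a harmonic polynomial of degree two, the Funk--Hecke formula gives
\[
\int Y\rmd\mu=-5\int_{\Sp}Y\,\Delta^{-1}\mu=10\pi\int_{-1}^1x\,\big(b_i(x)-b_j(x)\big)P_2(x)\rmd x .
\]
For $x>0$ we have $b_i(x)=\int_0^xB_i(A)A(x^2-A^2)^{-1/2}\rmd A$, and
\[
\int_A^1\frac{xP_2(x)}{\sqrt{x^2-A^2}}\rmd x=A^2\sqrt{1-A^2}.
\]
This proves \eqref{quad}.
\end{proof}

For small $\ve$ the body $\Omega_\ve$ is convex. It has the even defining function $d_\ve=d_*\circ X_{h_\ve}^{-1}$, which tends to $d_*$. Functions on $\Omega_\ve$ are compared with functions on $\B$ by composing with $X_{h_\ve}$.

It remains to find a nonnegative first integral of $W_\ve$ with density $\one_{\Omega_\ve}\Delta W_\ve$. The simplest first integrals are the functions of $|Z_1|,|Z_2|,|Z_3|$, which populate whole boxes. To describe the densities they produce, let $u_i=y_i^2$. On even functions,
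\[
\pa_{u_i}M=\frac1{2y_i}\pa_{y_i}M=\frac12\int_0^1(\pa_{y_i}^2M)(\dots,ty_i,\dots)\rmd t .
\]
So a smooth even function on $\Omega_\ve$ is a smooth function of $u$, and the operator
\[
\cD_\ve=-\pa_{u_1}\pa_{u_2}\pa_{u_3}
\]
satisfies
\begin{equation}\label{Dbound}
\|\cD_\ve M\|_{L^\infty}\le\|\pa_{y_1}^2\pa_{y_2}^2\pa_{y_3}^2M\|_{L^\infty}.
\end{equation}
If $M_\ve\to M$, then $\cD_\ve M_\ve\to\cD_0M$ uniformly.

\begin{lemma}\label{box}
Let $\ve$ be small and let $M\in C^\infty(\Omega_\ve)$ be even, with $M=O(d_\ve^3)$ and $\cD_\ve M\geq0$. Then there is a bounded, compactly supported first integral $f_{\rm box}\geq0$ of $W_\ve$ with $\rho[f_{\rm box}]=M\one_{\Omega_\ve}$.
\end{lemma}

\begin{proof}
Since $\pa_{u_i}d_\ve\to-1$, the image of $\Omega_\ve$ in the octant $\{u_i\geq0\}$ is stable under decreasing any $u_i$. Let $N(u)$ equal $\cD_\ve M$ on this image and zero on the rest of the octant. The derivatives of $M$ of order at most two vanish on $\{d_\ve=0\}$, so three integrations give
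\[
M\one_{\Omega_\ve}=\int_{[0,\infty)^3}N(u+u')\rmd u'.
\]
Define
\[
f_{\rm box}=\frac1{\pi^3}\int_{\R^3}N\big(|Z_1|^2+w_1^2,\,|Z_2|^2+w_2^2,\,|Z_3|^2+w_3^2\big)\rmd w,\qquad Z=\Psi_\ve(x,v).
\]
We integrate in $v$, using $|Z_i|^2=u_i+v_i^2$ and polar coordinates in each $(v_i,w_i)$ plane. The result is the previous integral.
\end{proof}

Boxes thus produce a cone of densities which vanish at the boundary, and the condition $\cD_\ve M>0$ survives perturbation. The rest of the density has to come from admissible functions. This motivates the construction of the next section.

\section{The orbit superposition}

We begin with the closed orbits which graze the boundary. Call $k\geq0$ an \emph{edge weight} if it is an orbital function on $\{s\geq0\}$, smooth up to $s=0$, such that
\begin{itemize}
\item[] \textbf{(E1)} the support of $k$ is a compact subset of $\mathcal{U}=\{s<S\}\cap\{|Z_i|>a,\ i=1,2,3\}$, and
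\item[] \textbf{(E2)} for each $x\in\Sp$ there is $v\perp x$ with $k(x,v)>0$.
\end{itemize}

Fix such a $k$ and a compact invariant neighborhood $K\subset\mathcal{U}$ of its support. Suppose that $\Psi_\ve(x,v)\in K$. By Lemma \ref{closed}, $t\mapsto d_\ve(x(t))$ has period $\pi$, and for small $\ve$ it is $C^2$ close to a translate of $s\cos^2t+S\sin^2t$. It therefore has a unique minimum modulo $\pi$, which is non-degenerate. Let $s_\ve$ be the minimum value and $\pm p_\ve$ the points where it is attained. These are smooth first integrals which tend to $s$ and $\pm p$, and the orbit stays in $\Omega_\ve$ exactly when $s_\ve\geq0$.

We transplant $k$ to $\{s_\ve\geq0\}$ by
\[
k_\ve=k(\lambda\Psi_\ve),\qquad \lambda^2=\frac{1-s_\ve}{1-s\circ\Psi_\ve},
\]
where the factor $\lambda\to1$ ensures that $s(\lambda\Psi_\ve)=s_\ve$. For small $\ve$ this is a nonnegative first integral supported in the interior of $\Psi_\ve^{-1}(K)$, and we extend it by zero. For $j=0,1,2$ and even $g\in C^\infty(\Sp)$, we define the first integrals
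\[
e_j[g]=s_\ve^{\,j-1/2}\,k_\ve\;g(p_\ve/|p_\ve|)\,\one_{s_\ve>0}.
\]

\begin{lemma}\label{edge}
For small $\ve$, the density of $e_j[g]$ vanishes outside $\Omega_\ve$. In the interior it equals $d_\ve^{\,j}R_j[g]$, where $R_j[g]\in C^\infty(\Omega_\ve)$ is even and depends continuously on $(\ve,g)$ at $\ve=0$. On $\pa\Omega_\ve$,
\begin{equation}\label{trace}
R_j[g](x)=g(x/|x|)\,R_j[1](x),\qquad R_j[1](x)>0.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $s_\ve\le d_\ve(x)$. Extend $k$ smoothly across $s=0$, so that $e_j[g]$ is $(s_\ve)_+^{j-1/2}$ times a smooth compactly supported function. By a partition of unity we may work near one point $(x,v)$ of phase space. We distinguish cases according to the values at $\ve=0$. The non-degeneracy conditions used below are open, so the changes of variables persist for small $\ve$ and converge as $\ve\to0$.

If $s<0$ there is no contribution. If $s>0$, then $x$ is an interior point and the integrand is smooth.

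Suppose that $s=0$ and $|x|<1$. Since $|p|^2$ is the maximum of $(x\cdot e)^2+(v\cdot e)^2$ over $e\in\Sp$, we have
\begin{equation}\label{grads}
|\nabla_vs|^2=4\big(|p|^2-(x\cdot p)^2/|p|^2\big)\geq4(|p|^2-|x|^2)=4(d_*-s).
\end{equation}
So $s_\ve$ can be used as one of the velocity coordinates. The contribution has the form $\int_0^\infty s^{j-1/2}G(x,s)\rmd s$ with $G$ smooth and compactly supported, and it is smooth in $x$.

Suppose finally that $s=0$ and $|x|=1$, so that $x=\pm p$. Nearby, the time needed to reach the minimum of $d_\ve$ is a smooth nonvanishing multiple of $\nu=v\cdot\nabla d_\ve(x)$. Hence $d_\ve(x)-s_\ve=\tau^2$, where $\tau$ is a smooth positive multiple of $\nu$. Taking $\tau$ as a velocity coordinate and integrating out the other two, we obtain
\[
\int(d_\ve-\tau^2)_+^{j-1/2}G(x,\tau)\rmd\tau=d_\ve^{\,j}\int_{-1}^1(1-r^2)^{j-1/2}\,G\big(x,r\sqrt{d_\ve}\big)\rmd r
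\]
with $G$ smooth. Only the even part of $G$ in $\tau$ contributes, and this is a smooth function of $(x,\tau^2)$ depending continuously on $G$ \cite{W43}. So the last integral is smooth up to the boundary. On the boundary it is a positive multiple of $G(x,0)$, which is the integral of $k_\ve g$ against a positive weight over velocities tangent to $\pa\Omega_\ve$. For these velocities $p_\ve=\pm x$, and \eqref{trace} follows from \textbf{(E2)}.
\end{proof}

Kurth's function is not admissible, and its singular part is not given by an edge weight. The next lemma populates the same ball in a different way, and it is here that $a$ is chosen. We fix a smooth function $0\le\chi\le1$ on $\R$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$.

\begin{lemma}\label{base}
There are $a\in(0,1)$, an edge weight $k_*$, and a smooth admissible function $f_{\rm int}\geq0$ with compact support in $\{s>0\}$, such that
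\[
M_*:=3-\rho\big[s^{-1/2}k_*\one_{s>0}\big]-\rho[f_{\rm int}]
\]
satisfies $M_*=O(d_*^3)$ and $\cD_0M_*>0$ on $\B$.
\end{lemma}

\begin{proof}
All distribution functions in this proof are extended by zero from $\{s>0\}$.

\medskip
\emph{Step 1. Removing the circular orbits near the boundary.} Consider the formally self-adjoint Euler--Poisson--Darboux operator
\[
\cL G=\pa_s\big((S-s)G_S\big)+\pa_S\big((S-s)G_s\big)=2(S-s)G_{sS}+G_s-G_S .
\]
For smooth $\phi$, the orbit average $U(s,S)=\frac1{2\pi}\int_0^{2\pi}\phi(s\cos^2t+S\sin^2t)\rmd t$ of $\phi(d_*)$ satisfies
\[
\cL U=\frac1{2\pi}\int_0^{2\pi}\pa_t\big(\phi'\sin t\cos t\big)\rmd t=0.
\]
By \eqref{liouville}, for any $F=F(s,S)$,
\begin{equation}\label{radial}
\int\phi(d_*)F\rmd x\rmd v=2\pi^3\iint_{0<s<S<1}UF\,(S-s)\rmd s\rmd S .
\end{equation}
Let $G=q^{1/2}-\frac1{56}q^{7/2}$. Since $\cL q^\gamma=\gamma(2\gamma+1)(S-s)q^{\gamma-1}$, we have
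\[
\frac{\cL G}{S-s}=q^{-1/2}-\tfrac12q^{5/2}.
\]

Choose a smooth nondecreasing $\zeta(\sigma)$ which vanishes for $\sigma\le\sigma_1$, where $\sigma_1>0$, equals $1$ for $\sigma\geq\frac12$, and satisfies
\begin{equation}\label{zeta}
\sigma^2\zeta''\geq-\zeta-\sigma\zeta'.
\end{equation}
For instance, let $\zeta_0$ be a smooth nondecreasing step from $0$ to $1$ on $[-1,0]$ which is convex where $\zeta_0\le\frac12$, and take $\zeta=\zeta_0(L^{-1}\log2\sigma)$ with $L$ large. Define
\begin{equation}\label{f1}
f_1=\frac3{\pi^2}\frac{\cL(\zeta G)}{S-s}
=\frac3{\pi^2\sqrt q}\Big[\zeta\big(1-\tfrac12q^3\big)+\sigma\zeta'\big(1-\tfrac18q^3\big)+2q\zeta''\big(1-\tfrac1{56}q^3\big)\Big].
\end{equation}
The bracket is a smooth function on phase space. It is nonnegative for $s\geq0$, by \eqref{zeta} and $0\le q\le\min(1,\sigma^2/4)$, and it is at least $\frac12$ if also $\sigma\geq\frac12$.

We claim that the cutoff does not affect the density. Put $\widetilde G=(1-\zeta)G$ and insert $F=\cL\widetilde G/(S-s)$ in \eqref{radial}. As $\cL U=0$, Green's formula leaves only the flux of
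\[
(S-s)\big(U\widetilde G_S-\widetilde GU_S,\;U\widetilde G_s-\widetilde GU_s\big)
\]
through the boundary of the triangle. This vanishes on $s=S$, and near $S=1$ because $\widetilde G=0$ there. Through $\{s=\delta\}$ it is $O(\sqrt\delta)$. The density of $F$ is radial, so it is zero. By \eqref{kurth}, there is then $c_1>0$ with
\begin{equation}\label{margin}
\rho[f_1]=3-c_1d_*^3,\qquad\text{and}\qquad \cD_0(c_1d_*^3)=6c_1 .
\end{equation}
In the two remaining steps we use up only part of this margin.

\medskip
\emph{Step 2. Removing small amplitudes near the boundary.} In the layer $0\le s\le\sigma_1/4$ we have $f_1=s^{-1/2}k_1$, where $k_1\geq0$ is smooth and supported in $\{S-s\geq\sigma_1/2\}$. We regard $k_1$ as a function of the pair $(p,v')$ in \eqref{ellipse}. It is bounded below where $|v'|^2\le\frac12$. For small $a_1>0$ put
\[
\vartheta=\prod_{i=1}^3\Big(1-\chi\big(|Z_i|^2/a_1^2\big)\Big),\qquad |Z_i|^2=p_i^2+v_i'^2,\qquad w=\frac{v'}{\sqrt{S-s}} .
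\]
We look for $k_2=k_1\vartheta\,(1+P_p(w))$, where $P_p$ is a polynomial of degree at most $12$ on the plane $p^\perp$, such that for each $p$
\begin{equation}\label{moments}
\int_{p^\perp}(k_2-k_1)\,Q(w)\sqrt{S-s}\rmd v'=0\qquad\text{for all polynomials $Q$ of degree at most }12 .
\end{equation}

This is a linear system for $P_p$. Its matrix is the Gram matrix of the weight $k_1\vartheta\sqrt{S-s}$, and its right side consists of the moments of $k_1(1-\vartheta)\sqrt{S-s}$. Now $|Z_i|\le a_1$ requires $|p_i|\le a_1$, and then it confines $v'$ to a strip of width $O(a_1)$ in $p^\perp$. So as $a_1\to0$, uniformly in $p$, the right side tends to zero and the matrix tends to the positive definite Gram matrix of $k_1\sqrt{S-s}$.

We fix $a_1$ so small that the system is uniquely solvable, that $|P_p|\le\frac12$ on the support of $k_1$, and that $\vartheta=1$ somewhere in each disc $\{|v'|^2\le\frac12\}$. Then $k_2\geq0$ is smooth, satisfies \textbf{(E2)}, and vanishes if some $|Z_i|\le a_1/\sqrt2$. By uniqueness it is even, and in particular invariant under $(p,v')\mapsto(-p,-v')$, so it is an orbital function.

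For small $\eta>0$ define
\[
f_2=f_1+s^{-1/2}\chi(s/\eta)(k_2-k_1).
\]
This is nonnegative, because in the layer it is a convex combination of $s^{-1/2}k_1$ and $s^{-1/2}k_2$. We claim that $m=\rho[f_2-f_1]$ satisfies
\begin{equation}\label{mbound}
\|m\|_{C^6(\B)}\le C\sqrt\eta,\qquad m=O(d_*^7),
\end{equation}
with $C$ independent of $\eta$.

Fix a small $d_0\le\sigma_1/4$ and let $\eta\le d_0/4$. Where $d_*\geq d_0/2$, we can use $s$ as a velocity coordinate by \eqref{grads}. There $m=\int_0^\eta s^{-1/2}\chi(s/\eta)G(x,s)\rmd s$ with $G$ smooth and independent of $\eta$, and the bound follows.

In the collar $d_*\le d_0$ we replace the time $t$ by $\tau=\sqrt{S-s}\,\sin t$. Using $S-s=|p|^2/(1+|w|^2)$, we get
\[
x=p\cos t+\tau w,\qquad d_*(x)=s+\tau^2,\qquad \cos t=\Big(1-\frac{\tau^2(1+|w|^2)}{|p|^2}\Big)^{1/2},
\]
and \eqref{liouville} becomes
\[
\rmd x\rmd v=\frac{\sqrt{S-s}}{|p|\cos t}\rmd p\rmd v'\rmd\tau .
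\]
Write $\hat x=x/|x|$ and $\hat p=p/|p|$. For fixed $s$ and small $\tau$, the map $(\hat p,v')\mapsto\hat x$ is a submersion on the support of $k_1$, since for $\tau=0$ it is the projection onto $\hat p$. So there is a smooth function $G(\hat x,s,\tau)$ such that, for all $\phi\in C^\infty(\Sp)$,
\[
\int_{\Sp}\phi\,G\rmd\hat x=\int_{\Sp}\int_{p^\perp}(k_2-k_1)\sqrt{S-s}\;\frac{\phi(\hat x)}{\cos t}\rmd v'\rmd\hat p .
\]
For fixed $p$, the $n$-th Taylor coefficient of $\phi(\hat x)/\cos t$ at $\tau=0$ is a polynomial in $w$ of degree at most $n$. By \eqref{moments}, $G=O(\tau^{13})$. The even part of $G$ is therefore $\tau^{14}$ times a smooth function of $(\hat x,s,\tau^2)$. Substituting $\tau^2=d_*-s$, we arrive at
\[
m(x)=\int_0^{d_*}s^{-1/2}\chi(s/\eta)\,(d_*-s)^{13/2}\,\widetilde G(\hat x,s,d_*-s)\rmd s,
\]
with $\widetilde G$ smooth and independent of $\eta$. We may differentiate six times under the integral without producing boundary terms, and \eqref{mbound} follows.

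By \eqref{Dbound} we can now fix $\eta$ so that $|\cD_0m|\le c_1$. We split
\[
f_2=s^{-1/2}k_*+F,\qquad k_*=\chi(2s/\eta)\,k_2,\qquad F=\big(1-\chi(2s/\eta)\big)f_2 .
\]
Then $k_*$ is an edge weight for any $a<a_1/2$. The function $F\geq0$ is orbital and compactly supported in $\{s\geq\eta/4\}$. It is smooth, since $f_2$ vanishes near the circular orbits in the layer where the cutoffs vary.

\medskip
\emph{Step 3. Averaging the small amplitudes in the interior.} Let $\langle\cdot\rangle_i$ denote the average over rotations of $Z_i$ alone, and put
\[
\Pi_iF=F-\chi\Big(\frac{|Z_i|^2}{2a^2}\Big)\big(F-\langle F\rangle_i\big),\qquad f_{\rm int}=\Pi_1\Pi_2\Pi_3F .
\]
The operators $\Pi_i$ commute, and they preserve nonnegativity and the class of orbital functions. As $\Pi_iF=\langle F\rangle_i$ on $\{|Z_i|\le a\}$, the function $f_{\rm int}$ is admissible. Its support lies within $O(a)$ of that of $F$, hence in $\{s>0\}$ if $a$ is small.

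The difference $f_{\rm int}-F$ is a signed sum, over nonempty $I\subset\{1,2,3\}$, of the terms
\[
\Big(\prod_{i\in I}\chi\Big(\frac{|Z_i|^2}{2a^2}\Big)\Big)F_I,\qquad F_I=\prod_{i\in I}\big(1-\langle\cdot\rangle_i\big)F .
\]
For $i\in I$ the function $F_I$ vanishes on $\{Z_i=0\}$. Since it is even, it vanishes there to second order. This compensates for the factor $a^{-2}$ produced by two derivatives of the corresponding cutoff. Hence $\pa_{x_1}^2\pa_{x_2}^2\pa_{x_3}^2$ of each term is bounded uniformly in $a$. Each term is also supported where some $|v_i|\le\sqrt2\,a$. Integrating in $v$ and using \eqref{Dbound}, we get
\[
\big|\cD_0\,\rho[f_{\rm int}-F]\big|\le Ca .
\]
We fix $a<a_1/2$ so that this is at most $c_1$. Then
\[
M_*=c_1d_*^3-m-\rho[f_{\rm int}-F],
\]
and the last term vanishes near $\Sp$. By \eqref{margin} and \eqref{mbound}, $M_*=O(d_*^3)$ and $\cD_0M_*\geq4c_1$.
\end{proof}

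We can now construct the solution. Take $a$, $k_*$ and $f_{\rm int}$ from Lemma \ref{base}. Given $B_1,B_2,B_3$, take $\Psi_\ve$ and $\Omega_\ve$ from Lemmas \ref{closed} and \ref{domain}, and form $e_j[g]$ with the edge weight $k=k_*$. The function $f_{\rm int}\circ\Psi_\ve$ is a smooth first integral of $W_\ve$. For small $\ve$ its density is supported in the interior of $\Omega_\ve$. By Lemma \ref{edge},
\[
M^{(0)}:=\Delta W_\ve-\rho[f_{\rm int}\circ\Psi_\ve]-\rho\big[e_0[1]\big]
\]
is smooth and even on $\Omega_\ve$, and $M^{(0)}\to M_*$ as $\ve\to0$.

We remove the first three Taylor coefficients of $M^{(0)}$ at the boundary, one at a time. Suppose that $j\le2$, that $M^{(j)}$ is divisible by $d_\ve^{\,j}$, and that $M^{(j)}\to M_*$. Define
\[
g_j\big(x/|x|\big)=\frac{(M^{(j)}/d_\ve^{\,j})(x)}{R_j[1](x)}\quad\text{for }x\in\pa\Omega_\ve,\qquad M^{(j+1)}=M^{(j)}-\rho\big[e_j[g_j]\big].
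\]
By \eqref{trace}, $M^{(j+1)}$ is divisible by $d_\ve^{\,j+1}$. Since $M_*=O(d_*^3)$, we have $g_j\to0$, and so $M^{(j+1)}\to M_*$ by Lemma \ref{edge}.

After three steps, $M^{(3)}=O(d_\ve^3)$ and $\cD_\ve M^{(3)}\to\cD_0M_*>0$ uniformly. For small $\ve$, Lemma \ref{box} therefore provides $f_{\rm box}\geq0$ with density $M^{(3)}\one_{\Omega_\ve}$. We set
\begin{equation}\label{final}
f=f_{\rm box}+f_{\rm int}\circ\Psi_\ve+s_\ve^{-1/2}k_\ve\big(1+g_0+s_\ve g_1+s_\ve^2g_2\big)\one_{s_\ve>0},
\end{equation}
where the $g_j$ are evaluated at $p_\ve/|p_\ve|$. Since $g_j\to0$, all three terms are nonnegative for small $\ve$.

By construction $\rho[f]=\one_{\Omega_\ve}\Delta W_\ve$, which gives (ii). By \eqref{selfpot}, the potential $\Phi$ of this density satisfies $\nabla\Phi=\nabla W_\ve$ on $\Omega_\ve$, and $\nabla\Phi$ is Lipschitz on $\R^3$ by the Schauder estimates quoted above. Together with \eqref{flow}, this gives (iii). The function $f$ is supported over $\Omega_\ve$ and is invariant under the flow of $W_\ve$, which preserves $\rmd x\rmd v$. So it solves \eqref{vlasov} in the sense of distributions.

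The only unbounded term in \eqref{final} is $O(s_\ve^{-1/2})$. We have $\nabla s_\ve\neq0$ on its support, because $s=1-|p|^2$ has nonzero derivative under dilations of $Z$. Hence $f\in L^p$ for $p<2$. Replacing $f$ by $\frac12(f(x,v)+f(x,-v))$ changes none of these properties, and (i) follows.

Finally, $\rho$ is even, so its center of mass is the origin and its second moment tensor is diagonal. If the $I_i$ are distinct, \eqref{quad} shows that the diagonal entries are distinct for small $\ve\neq0$. An isometry preserving $\rho$, or the exterior potential, preserves the center of mass and the trace-free part of this tensor, since both are determined by the expansion of $\Phi$ at infinity. It is therefore a sign change of the coordinates. This proves (iv) and Theorem \ref{mainthm}. \qed

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}
\bibitem{AES17} J. An, N. W. Evans and J. L. Sanders, Reflection symmetries of isolated self-consistent stellar systems, arXiv:1610.01701.
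\bibitem{ABS08} L. Andersson, R. Beig and B. G. Schmidt, Static self-gravitating elastic bodies in Einstein gravity, \emph{Comm. Pure Appl. Math.} 61 (2008).
\bibitem{AKR11} H. Andr\'easson, M. Kunze and G. Rein, Existence of axially symmetric static solutions of the Einstein--Vlasov system, \emph{Comm. Math. Phys.} 308 (2011).
\bibitem{BFH86} J. Batt, W. Faltenbacher and E. Horst, Stationary spherically symmetric models in stellar dynamics, \emph{Arch. Rational Mech. Anal.} 93 (1986).
\bibitem{BT08} J. Binney and S. Tremaine, \emph{Galactic Dynamics}, 2nd ed., Princeton University Press, 2008.
\bibitem{DLM21} M. Dalla Riva, M. Lanza de Cristoforis and P. Musolino, \emph{Singularly Perturbed Boundary Value Problems}, Springer, 2021.
\bibitem{dZ85} T. de Zeeuw, Elliptical galaxies with separable potentials, \emph{Mon. Not. R. Astron. Soc.} 216 (1985).
\bibitem{DEG} T. D. Drivas, T. M. Elgindi and D. Ginsberg, On the existence of fibered three-dimensional perfect fluid equilibria without continuous Euclidean symmetry, arXiv:2510.02955.
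\bibitem{F66} K. C. Freeman, Structure and evolution of barred spiral galaxies I--III, \emph{Mon. Not. R. Astron. Soc.} 133--134 (1966).
\bibitem{GLT26} J. G\'omez-Serrano, L. Liehr and M. A. Taylor, Counterexamples to Grad's conjecture, arXiv:2609.24739.
\bibitem{JS22} J. Jang and J. Seok, On uniformly rotating binary stars and galaxies, \emph{Arch. Rational Mech. Anal.} 244 (2022).
\bibitem{KN77} D. Kinderlehrer and L. Nirenberg, Regularity in free boundary problems, \emph{Ann. Scuola Norm. Sup. Pisa} (4) 4 (1977).
\bibitem{K78} R. Kurth, A global particular solution to the initial-value problem of stellar dynamics, \emph{Quart. Appl. Math.} 36 (1978).
\bibitem{LL} L. D. Landau and E. M. Lifshitz, \emph{Mechanics}, 3rd ed., Pergamon, 1976.
\bibitem{La26} M. Landreman, Analytic toroidal 3D MHD equilibria and steady Euler flows with invariant surfaces, arXiv:2609.26742.
\bibitem{Li33} L. Lichtenstein, \emph{Gleichgewichtsfiguren rotierender Fl\"ussigkeiten}, Springer, 1933.
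\bibitem{L70} D. Lortz, \"Uber die Existenz toroidaler magnetohydrostatischer Gleichgewichte ohne Rotationstransformation, \emph{Z. Angew. Math. Phys.} 21 (1970).
\bibitem{R00} G. Rein, Stationary and static stellar dynamic models with axial symmetry, \emph{Nonlinear Anal.} 41 (2000).
\bibitem{R07} G. Rein, Collisionless kinetic equations from astrophysics: the Vlasov--Poisson system, in \emph{Handbook of Differential Equations: Evolutionary Equations}, vol. 3, Elsevier, 2007.
\bibitem{S79} M. Schwarzschild, A numerical model for a triaxial stellar system in dynamical equilibrium, \emph{Astrophys. J.} 232 (1979).
\bibitem{St87} T. S. Statler, Self-consistent models of perfect triaxial galaxies, \emph{Astrophys. J.} 321 (1987).
\bibitem{SW17} W. A. Strauss and Y. Wu, Steady states of rotating stars and galaxies, \emph{SIAM J. Math. Anal.} 49 (2017).
\bibitem{W43} H. Whitney, Differentiable even functions, \emph{Duke Math. J.} 10 (1943).
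\end{thebibliography}

\end{document}
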